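\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb,amsthm,amsmath,geometry,hyperref}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trop}{trop}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\U}{\mathbb U}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Qq}{\mathbb Q}
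\newcommand{\Zz}{\mathbb Z}
\newcommand{\Nn}{\mathbb N}
\newcommand{\CO}{\mathcal O}
\newcommand{\m}{\mathbf m}
\newcommand{\bk}{\mathbf k}
\newcommand{\sub}{\subseteq}
\renewcommand{\phi}{\varphi}

\title[Groups interpretable in algebraically closed valued fields]{On the structure of groups interpretable in algebraically closed valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every group interpretable in an algebraically closed valued field $K$, of any characteristic and residue characteristic, has a finite series of definable normal subgroups in which each factor is a definable section of $\GL_n(K)$, a definable section of an abelian variety, or a group definable in the value group. Factors of the last kind cannot be avoided. This settles a problem of Hrushovski and Rideau-Kikuchi.

As an application, every subgroup of an interpretable group is elementary amenable or contains a non-abelian free group.
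\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Halevi, Hasson and Peterzil, \cite{HHP1}, showed that in several tame valued fields of characteristic $0$ every infinite interpretable group has, modulo a finite normal subgroup, an infinite type-definable subgroup living in one of four sorts: the field $K$, the residue field $\bk$, the value group $\Gamma$, or the quotient $K/\CO$ by the valuation ring. Their analysis is local. It leads to a description of the definably semisimple groups, \cite{HHP2}, but it does not say what an arbitrary interpretable group is made of.

For algebraically closed valued fields this global question was posed by Hrushovski and Rideau-Kikuchi, \cite[Problem 1.10]{HR}: does every interpretable group have a finite series of definable normal subgroups whose factors all come from algebraic groups over $K$? We answer it here, in every characteristic.

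By a \emph{section} of an interpretable group we mean a group definably isomorphic to $H/N$, where $N\trianglelefteq H$ are definable subgroups of the given group. A \emph{linear section} is a section of some $\GL_n(K)$. For example, $\GL_n(\bk)$, $\GL_n(\CO/a\CO)$, $K/\CO$, $\Gamma$ and all finite groups are linear sections. A group is \emph{$\Gamma$-internal} if it is definably isomorphic to a group definable in $(\Gamma,+,<)$. Our main result is:

\begin{theorem}[Section \ref{S:main}]\label{T:main}
Let $G$ be a group interpretable in a non-trivially valued algebraically closed field $K$. Then there are definable normal subgroups
\[1=G_0\le G_1\le\dots\le G_k=G\]
of $G$ such that each $G_{i+1}/G_i$ is one of the following:
\begin{enumerate}
\item a section of $\GL_n(K)$, for some $n$;
\item a section of $\mathbf A(K)$, for some abelian variety $\mathbf A$ over $K$;
\item a $\Gamma$-internal group.
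\end{enumerate}
\end{theorem}

Thus the only possible obstruction to a positive answer comes from the piecewise linear groups in (3), which are all abelian-by-finite. This obstruction does occur:

\begin{theorem}[Section \ref{S:examples}]\label{T:torus}
Assume that the value group of $K$ is $\Rr$. Let $Y\sub\Rr^2$ be a lattice with a basis whose four coordinates are linearly independent over $\Qq$. Then no infinite section of the interpretable group $\Rr^2/Y$ is a section of an algebraic group over $K$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The problem in \cite{HR} speaks of definable homomorphic images of algebraic groups. We take this to mean sections, so as to include groups such as $\GL_n(\CO/a\CO)$. Theorem \ref{T:torus} gives a negative answer under this reading, and hence under any narrower one.
\item By compactness, the series in Theorem \ref{T:main} can be defined uniformly when $G$ varies in a definable family.
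\item Our results concern pure algebraically closed valued fields. We do not treat the expansions, or the real closed and $p$-adic fields, considered in \cite{HHP1}.
\end{enumerate}
\end{remark}

Theorem \ref{T:main} reduces questions on interpretable groups to questions on matrices. We give one such application, a Tits alternative. The subgroups in it need not be definable.

\begin{theorem}[Section \ref{S:main}]\label{T:tits}
Let $G$ be a group interpretable in an algebraically closed valued field. Then every subgroup of $G$ is elementary amenable or contains a non-abelian free group. In particular, periodic subgroups of $G$ are locally finite.
\end{theorem}

Let us outline the proof of Theorem \ref{T:main}. The part of $G$ that has coordinates in $K$ is handled by the adjoint action and a group configuration theorem. The difficulty lies in the groups of dimension $0$, which are coded by lattices alone and come with no visible action on anything linear.

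The idea is that a layer such as $\CO/a\CO$ has the valuation ring of another field as a quotient: that field is the residue field $K_\Delta$ of a coarsening of the valuation. We show that, up to a $\Gamma$-internal quotient, a $0$-dimensional group $B$ is exhausted by a definable chain $(B_r)_{r\in\Gamma}$ of normal subgroups such that $B_{r'}/B_r$ has size at most a multiple of $r'-r$. Near any $r$ this chain produces a group interpretable in $K_\Delta$, usually of positive dimension, and defined over a valued field of smaller rank. By induction that group has a series as required. We lift the series to $B_{r+\epsilon}/B_{r-\epsilon}$ and cover a bounded interval by finitely many such steps. The unbounded part of $B$ needs a separate argument: far enough out in the space of lattices, most translations of $B$ are induced by linear maps.

\subsection{Previous work}
Hrushovski and Rideau-Kikuchi, \cite{HR}, proved that an abelian group interpretable in an algebraically closed valued field is an extension of a $\Gamma$-internal group by a directed union of stably dominated groups, and that a connected stably dominated group maps to an algebraic group with a $0$-dimensional kernel. Wang, \cite{Wang}, extended the latter result to definably amenable groups, and we use his theorem. These results do not describe the kernel. Hils, Hrushovski and Simon, \cite{HHS}, filter the stably dominated subgroups of algebraic groups, in residue characteristic $0$, by their maximal $\CO/t\CO$-internal quotients. This is the closest precedent for our chain $(B_r)$.

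The local theory of \cite{HHP1} is continued in \cite{HHP2,HHP3}; for algebraically closed fields it requires residue characteristic $0$. Gismatullin, Halupczok and Macpherson, \cite{GHM}, classify the definably simple groups in the field sort, assuming linearity when the characteristic is positive.

Several of our tools are borrowed. Section \ref{ss:absorbing} adapts the treatment of abelian groups in \cite[\S5]{HR}, and Lemma \ref{L:intersection} follows the construction of maximal internal quotients in \cite{HR,HHS}. Coding types by valuations on spaces of polynomials, and working with two comparable valuations, are techniques from \cite{HL}. Claim \ref{C:volume} is modelled on the entropy method for random walks, \cite{KV}. The local analysis in Section \ref{S:positive} goes back to Pillay, \cite{Pil}, and Ma\v r\'\i kov\'a, \cite{Mar}, and is used in the same way in \cite{HHP1,HHP2}.

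\subsection{Structure of the paper}
Section \ref{S:prelim} collects background, and Section \ref{S:short} introduces our measure of size for imaginary sets. In Section \ref{S:absorbing} we show that $0$-dimensional groups have enough stably dominated types with large stabilisers. In Section \ref{S:zero} we use them to construct the chain $(B_r)$, and we treat the unbounded part. Section \ref{S:positive} reduces the general case to dimension $0$, and Section \ref{S:lifting} lifts sections from $K_\Delta$ to $K$. Theorems \ref{T:main} and \ref{T:tits} are proved in Section \ref{S:main}, and Theorem \ref{T:torus} in Section \ref{S:examples}.

\section{Background and preliminaries}\label{S:prelim}

\subsection{Notation and terminology}
\textbf{We work in a monster model $\U$ of the theory $\mathrm{ACVF}$ of non-trivially valued algebraically closed fields, with all imaginary sorts. From now on ``definable'' means ``interpretable with parameters''.}

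The valuation is $v$ and the maximal ideal of $\CO$ is $\m$. We write $\Gamma(A)=\dcl(A)\cap\Gamma$. The letter $M$ denotes a small algebraically closed subfield; it is a model unless it is trivially valued. Its \emph{rank} is the number of non-zero convex subgroups of $\Gamma(M)$.

We use quantifier elimination freely. We also use that $\bk$ and $\Gamma$ are stably embedded and pure, and that $\mathrm{ACVF}$ is NIP, with all definable sets of finite dp-rank; see \cite{HHM1,Sim}. By the Baldwin--Saxl lemma, an intersection of uniformly definable, uniformly commensurable subgroups is a finite subintersection. A $\Gamma$-internal group is abelian-by-finite: in the topology of \cite{Pil} its inner automorphisms are piecewise affine and have finitely many germs at the identity, so the elements of its connected component have open centralisers.

\begin{definition}
Let $B'\le B$ be definable normal subgroups of a definable group $G$. A \emph{$G$-tower} of $B/B'$ is a finite chain of definable normal subgroups of $G$, going from $B'$ to $B$, whose factors are as in Theorem \ref{T:main}. A $G$-tower of $G$ is just called a \emph{tower}.
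\end{definition}

Each of the three kinds of factors is closed under sections, so $G$-towers pass to $G$-invariant sections. Having a tower given by prescribed formulas is a first-order condition. In particular, the existence of a tower does not depend on the model.

Let $S_n$ be the set of $\CO$-lattices in $K^n$ and $T_n=\{(\Lambda,\xi):\Lambda\in S_n,\ \xi\in\Lambda/\m\Lambda\}$. Direct sums embed finite products of these sorts into a single $T_n$. By elimination of imaginaries, \cite{HHM1}, every $M$-definable set embeds over $M$ into some $K^m\times T_n$.

Definable functions $T_n\to K$ have finite image. (The completion of a countable model of rank $1$ has countably many points in $T_n$, and uncountably many in each ball.) Hence
\[\dim(a/A):=\operatorname{trdeg}\big(\acl(Aa)\cap K\,/\,\acl(A)\cap K\big)\]
is an additive dimension that depends only on the field coordinates of $a$. The dimension of $X\sub K^m\times T_n$ is that of the Zariski closure of its projection to $K^m$. A $0$-dimensional $M$-definable set embeds over $M$ into some $T_n$. A definable subgroup of an algebraic group is open in its Zariski closure, for the valuation topology.

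A valued vector space of finite dimension over a maximally complete field has an orthogonal basis. Therefore every definable valuation $K^n\setminus\{0\}\to\Gamma$ has an orthonormal basis. In particular, a bounded definable subgroup $H\le\GL_n(K)$ is conjugate into $\GL_n(\CO)$, because it preserves the valuation $x\mapsto\inf_{h\in H}v(hx)$.

\subsection{Stably dominated types}
We write $\widehat X$ for the set of global stably dominated types concentrating on a definable set $X$. For types on a group, $p*q$ is the image of $p\otimes q$ under multiplication, and $p^{*N}$ is the $N$-fold product.

\begin{fact}\label{F:sd}
\begin{enumerate}
\item \cite[Proposition 2.9.1]{HL} A global definable type is stably dominated if and only if it is generically stable, if and only if every definable function into $\Gamma$ is constant on it. Such types are closed under $\otimes$ and definable images.
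\item \cite[\S2.2]{Sim} An $A$-definable generically stable type $p$ commutes with all invariant types, is the only $A$-invariant extension of $p|A$, and is finitely satisfiable in any model containing $A$. It obeys the \emph{majority rule}: given $\phi$ and a long enough Morley sequence $x_1,\dots,x_j$ over $A$, for all $b$ we have $\phi(x,b)\in p$ if and only if $\phi(x_i,b)$ holds for most $i$.
\item \cite[Theorem 3.1.1]{HL} The set $\widehat X$ is strict pro-definable. That is, for each formula $\phi$ the $\phi$-definitions of its members form a definable family, and $\widehat X$ is the inverse limit of these families.
\item \cite[Theorem 12.18]{HHM2} If $M$ is a maximally complete model then for every $a$ there are a tuple $\gamma$ from $\Gamma$ and an $M\gamma$-definable stably dominated type $s$ with $a\models s|M\gamma$.
\item \cite{CD} If moreover $\Gamma(M)=\Rr$ then every type over $M$ is definable. Equivalently, the trace on $M$ of any definable set is definable in $M$.
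\end{enumerate}
\end{fact}

\subsection{Lattices}\label{ss:lattices}
For lattices $\Lambda,\Lambda'$ let $d(\Lambda,\Lambda')$ be the least $v(t)\ge0$ such that $t\Lambda\sub\Lambda'\sub t^{-1}\Lambda$. We pull $d$ back to $T_n$, and let $T_n(r)$ be the closed ball of radius $r$ around $\CO^n$.

For $\gamma\in\Gamma^n$ let $\Lambda_\gamma=\{x:v(x_i)\ge\gamma_i\text{ for all }i\}$. Every lattice is of the form $u\Lambda_\gamma$, with $u$ upper unitriangular and $\gamma$ unique. For $z=(u\Lambda_\gamma,\xi)$ put $\gamma(z)=\gamma$ and
\[z^{[r]}=u\Lambda_{\gamma+(r,2r,\dots,nr)}\quad(r\ge0),\qquad z^{[r]}=z\quad(r<0).\]
This is well defined. Indeed, the unitriangular stabiliser of $\Lambda_{\gamma+(r,\dots,nr)}$ is given by the inequalities $v(u_{ij})\ge\gamma_i-\gamma_j-(j-i)r$, so it grows with $r$. Write $z\sim_rz'$ if $z^{[r]}=z'^{[r]}$. These equivalence relations become coarser as $r$ grows, and the same inequalities show that for $r\ge0$,
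\begin{equation}\label{E:ultra}
\gamma(z)=\gamma(z')\ \wedge\ d(z,z')\le r\quad\Longrightarrow\quad z\sim_rz'\quad\Longrightarrow\quad d(z,z')\le nr.
\end{equation}

Next, let $u=(u_0,\dots,u_n)$ range over $(K^n)^{n+1}$. If $u_1,\dots,u_n$ span a lattice $\Lambda$ containing $u_0$, put $\pi(u)=(\Lambda,u_0+\m\Lambda)$. For $z=(\Lambda,\xi)$ and a non-zero $P\in K[u]$, let $v_z(P)$ be the minimum of $v(P)$ on $\Lambda^{n+1}$. Then
\begin{equation}\label{E:gauss}
|v_z(P)-v_{z'}(P)|\le\deg(P)\,d(z,z').
\end{equation}
After scaling, $P$ reduces to a non-zero polynomial on $(\Lambda/\m\Lambda)^{n+1}$. Let $o_z(P)$ be its order of vanishing along $u_0=\xi$. Then $\tilde v_z=(v_z,o_z)$ is a valuation on $K(u)$ extending $v$, with values in the lexicographic product $\Gamma\times\Zz$.

\begin{lemma}\label{L:lift}
\begin{enumerate}
\item Any formula $\phi(z,y)$ over $M$, with $z\in T_n$ and $y$ a tuple of field variables, is equivalent to a Boolean combination of conditions $\tilde v_z(P(u,y))\le\tilde v_z(Q(u,y))$, with $P,Q\in M[u,y]$.
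\item If $M$ is a model and $z\in T_n$ then $z$ lies in a model $N\supseteq M$ such that $\Gamma(N)\sub\Gamma(Mz)+\Qq\epsilon$, where $\epsilon$ is infinitesimal with respect to $\Gamma(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebraic closure of $(K(u),\tilde v_z)$ is an elementary extension of $\U$ in which $\pi(u)=z$. For (1), eliminate quantifiers from $\phi(\pi(u),y)$. For (2), realise $\tp(u/Mz)$ in $\U$ and take $N=M(u)^{\mathrm{alg}}$.
\end{proof}

\subsection{Coarsenings}
Let $\Delta$ be a proper convex subgroup of $\Gamma$, with valuation ring $\CO_\Delta\supseteq\CO$ and maximal ideal $\m_\Delta$. The residue field $K_\Delta=\CO_\Delta/\m_\Delta$ is an algebraically closed valued field with value group $\Delta$. Let $M_\Delta\sub K_\Delta$ be the residue field of $M$, and let $\U_\Delta$ be the expansion of $\U$ by $\CO_\Delta$.

The structure $\U_\Delta$ is obtained from the model $(K,\CO_\Delta)$ of $\mathrm{ACVF}$ by adding a predicate to its residue field. Elimination of field quantifiers therefore gives the following, in any model; see \cite[\S9.3]{HL}.

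\begin{fact}\label{F:coarse}
A subset of $K_\Delta^n$ which is $M$-definable in $\U_\Delta$ is $M_\Delta$-definable in the valued field $K_\Delta$. This holds uniformly in families, so the members of a $\U_\Delta$-definable family of such sets are definably coded in $K_\Delta^{eq}$. Every $\U_\Delta$-definable function $K_\Delta^n\to\Gamma/\Delta$ has finite image.
\end{fact}

Assume that $\Delta\ne0$ and let $T_n(\Delta)=\bigcup_{r\in\Delta}T_n(r)$. Reduction modulo $\m_\Delta$ identifies $T_n(\Delta)$ with the sort $T_n$ of $K_\Delta$. The sets $wT_n(\Delta)$, for $w\in\GL_n(K)$, partition $T_n$. We call them the \emph{$\Delta$-classes}.

\begin{lemma}\label{L:trace}
Every $K_\Delta$-definable subset of $T_n(\Delta)$ is the trace of a $\U$-definable set. If $M$ is a model and $\Gamma(M)\sub\Delta$ then $M\prec K_\Delta$, and $X(K_\Delta)=X\cap T_n(\Delta)$ for every $M$-definable $X\sub T_n$.
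\end{lemma}
\begin{proof}
If $P\in\CO_\Delta[u]$ has non-zero reduction $\bar P$ and $z\in T_n(\Delta)$, then $\tilde v_z(P)=\tilde v_z(\bar P)$. Now apply Lemma \ref{L:lift}(1) in both fields.
\end{proof}

\section{Short sets}\label{S:short}

We need a notion of size for imaginary sets that does not depend on coordinates.

\begin{definition}
Let $\delta>0$. A definable set $X$ is \emph{$\delta$-short} if every definable function $X\to\Gamma$ takes finitely many values modulo the convex subgroup generated by $\delta$. It is \emph{short} if it is $\delta$-short for some $\delta$. A subgroup has \emph{short index} if its coset space is short.
\end{definition}

\begin{lemma}\label{L:short}
Let $\Delta$ be the convex subgroup generated by $\delta>0$. For a definable set $X$ the following are equivalent.
\begin{enumerate}
\item $X$ is $\delta$-short.
\item $\dim X=0$, and the image of any definable map $X\to T_n$ is covered by finitely many balls of radius $C\delta$, for some $C\in\Nn$.
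\item $X$ embeds definably into $T_n(C\delta)$, for some $n,C\in\Nn$.
\item There is a $\U_\Delta$-definable injection of $X$ into $K_\Delta^{eq}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (2)$\Rightarrow$(3), move each ball to the origin by a linear map. The implication (3)$\Rightarrow$(4) is clear, and (4)$\Rightarrow$(1) follows from Fact \ref{F:coarse}.

Assume (1). An infinite definable subset of $K$ contains a ball, so $\dim X=0$. Note also that if $v(c)\in\Delta$ then a $\delta$-short subset of $K/c\CO$ meets only finitely many cosets of $\CO_\Delta$. Otherwise its preimage in $K$, a Boolean combination of balls, contains a ball around some $x_0$ whose valuative radius is below $\Delta$, and the function $v(x-x_0)$ contradicts shortness.

We show, by induction on $n$, that $\CO_\Delta\Lambda$ takes finitely many values as $\Lambda$ ranges over a $\delta$-short subset of $S_n$. By saturation this gives (2). Let $\Lambda'=\Lambda\cap K^{n-1}$, and let $\gamma$ be the least valuation of a last coordinate in $\Lambda$. After a finite partition and a linear change of coordinates, there is $r\in\Delta$ such that $d(\Lambda',\CO^{n-1})\le r$ and $|\gamma|\le r$ throughout. Fix $c$ with $v(c)=r$. The set $\{y:(y,c)\in\Lambda\}$ is a coset of $\Lambda'$, so it determines an element of $(K/c^{-1}\CO)^{n-1}$. By the previous paragraph there are finitely many possibilities for $y$ modulo $\CO_\Delta^{n-1}$, and hence for $\CO_\Delta\Lambda=\CO_\Delta^{n-1}+\CO_\Delta(y,c)$.
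\end{proof}

Thus a $0$-dimensional subset of $K^m\times T_n$ is short exactly when its projection to $T_n$ lies in a ball, and this is a definable condition. Also, by saturation, if each $X_y$ in a definable family of subsets of $T_n$ is $\delta(y)$-short, for a definable function $\delta$, then $C$ and the number of balls in (2) can be chosen independently of $y$.

\begin{lemma}\label{L:closure}
\begin{enumerate}
\item The $\delta$-short sets are closed under definable subsets, definable images and finite unions. If the image and all fibres of a definable map are $\delta$-short then so is its domain.
\item A definable set which is a directed union of uniformly definable $\delta$-short sets is $\delta$-short.
\item The set of codes of a definable family of subsets of a $\delta$-short set is $\delta$-short.
\item If $\delta\in\Delta$ then every $\U_\Delta$-definable subset of a $\delta$-short set is definable in $\U$.
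\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ be a definable function into $\Gamma$ and $(X_y)$ a family of uniformly definable $\delta$-short subsets of its domain. By o-minimality $h(X_y)$ has a bounded number of convex components, each of length at most a multiple of $\delta$. This gives (2). The endpoints of the components are definable functions of $y$, which gives the last assertion of (1). The rest of (1) is clear. Clauses (3) and (4) follow from Lemma \ref{L:short}, Fact \ref{F:coarse} and Lemma \ref{L:trace}.
\end{proof}

\begin{corollary}\label{C:classes}
\begin{enumerate}
\item For $r<r'$, the $\sim_r$-classes contained in a given $\sim_{r'}$-class form an $(r'-r)$-short set.
\item Let $X\sub T_n$ be definable, $s\in\widehat X$, and $\Theta$ a definable family of maps $X\to T_n$. Then there is $R\in\Gamma$ such that each $\theta_*s$, for $\theta\in\Theta$, concentrates on a single $\sim_R$-class.
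\end{enumerate}
\end{corollary}
\begin{proof}
(1) If $r\ge0$, apply (\ref{E:ultra}) to the lattices $z^{[r]}$, which are all $\sim_{r'-r}$-equivalent. If $r<0$, apply it to the points themselves.

(2) The type $s$ concentrates on some $T_n(\delta)$. So each $\theta_*s$ concentrates on a ball of radius $C\delta$, with $C$ independent of $\theta$. The function $\gamma$ is constant on $\theta_*s$, so we can take $R=2C\delta$, by (\ref{E:ultra}).
\end{proof}

\section{Absorbing groups}\label{S:absorbing}

\subsection{Stabilisers of stably dominated types}\label{ss:absorbing}
\textbf{In this subsection $A$ is a definable normal subgroup of a definable group $G$, possibly equal to $G$.}

Let $\Theta$ be the group of permutations $x\mapsto hxh'$ of $A$, where $h,h'\in G$ and $hh'\in A$. A definable family $\Phi$ of subsets of $A$ is \emph{admissible} if it is $\Theta$-invariant. Any definable family is contained in an admissible one defined over the parameters of $A$ and $G$. For $s\in\widehat A$ let $\Stab_\Phi(s)$ be the definable group of those $g\in A$ for which $gs$ and $s$ contain the same members of $\Phi$.

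\begin{definition}
Let $p,s\in\widehat A$. We say that $s$ \emph{absorbs} $p$ if $as=a's$ whenever $(a,a')$ realises $p\otimes p$ over parameters defining $p$ and $s$. The group $A$ is \emph{absorbing} if every $p\in\widehat A$ is absorbed by some $s\in\widehat A$.
\end{definition}

Equivalently, $s$ absorbs $p$ if $p$ concentrates on a left coset of $\Stab_\Phi(s)$ for every admissible $\Phi$.

\begin{lemma}\label{L:average}
Let $A$ and $p\in\widehat A$ be defined over a maximally complete model $M$. Assume that $q$ is an $M$-invariant global type on $A$ such that $aq$ is the same for all $a\models p|M$. Then some $s\in\widehat A$ absorbs $p$.
\end{lemma}
\begin{proof}
Let $x\models q|M$, and take $\gamma$ and $s$ for $x$ as in Fact \ref{F:sd}(4). Let $(a,a')$ realise $p\otimes p$ over $M\gamma x$, and put $y=a\cdot x$ and $y'=a'\cdot x$. Since $p$ commutes with $q$ and $s$, the element $x$ realises both $q|Maa'$ and $s|M\gamma aa'$. The type $q'=aq=a'q$ is $M$-invariant, and $y,y'$ both realise $q'|Maa'$. Commuting again, $(a,a')$ realises $p\otimes p$ over $My$ and over $My'$.

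Let $f$ be an $M$-definable function into $\Gamma$, and let $f_0(y)$ be the constant value of $f(y,\cdot,\cdot)$ on $p\otimes p$. Then
\[f(y,a,a')=f_0(y)=f_0(y')=f(y',a,a'),\]
where the middle equality holds because $a,a'\models p|Mx$. As $\Gamma$ is stably embedded and eliminates imaginaries, it follows that $y$ and $y'$ have the same type over $M\gamma aa'$. Hence $as=a's$, by Fact \ref{F:sd}(2).
\end{proof}

\begin{proposition}\label{P:APhi}
Assume that $A$ is absorbing.
\begin{enumerate}
\item For all $p_1,p_2\in\widehat A$ there are $s_1,s_2\in\widehat A$ with $p_1*s_1=p_2*s_2$.
\item For admissible $\Phi$, the groups $\Stab_\Phi(s)$, $s\in\widehat A$, form a directed definable family. Their union $A_\Phi$ is normal in $G$, and $A/A_\Phi$ is $\Gamma$-internal.
\item $\bigcap_\Phi A_\Phi\sub A^{00}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $s$ absorb $p_1*p_1^{-1}*p_2*p_2^{-1}$. Varying only the last factor, we see that $s$ absorbs $p_2^{-1}$. So $p_2*p_2^{-1}$ concentrates on the stabiliser of $s$. Then $s$ absorbs $p_1*p_1^{-1}$, and the same argument applies to $p_1$. Thus $p_i*(p_i^{-1}*s)=s$ for $i=1,2$.

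(2) Since $\Phi$ is closed under right translations, $\Stab_\Phi(p)\sub\Stab_\Phi(p*s)$. So the family is directed, by (1). It is definable by Fact \ref{F:sd}(3), and it is closed under conjugation by $G$. Every member of $\widehat A$ concentrates on one coset of $A_\Phi$. By Fact \ref{F:sd}(4), all cosets therefore lie in $\dcl(M\cup\Gamma)$, for a suitable $M$. By compactness $A/A_\Phi$ is $\Gamma$-internal.

(3) By compactness in $\widehat A$, an element of the intersection stabilises a global type.
\end{proof}

We use two standard facts on NIP groups, see \cite[\S5]{HP} and \cite[Chapter 8]{Sim}. A definably amenable group $A$ has a global type, invariant over a small model, whose stabiliser is $A^{00}$. It also has a definable invariant measure; integrating along cosets, it follows that definable amenability is closed under extensions.

\begin{corollary}\label{C:amenable}
A definable group is absorbing if and only if it is definably amenable.
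\end{corollary}
\begin{proof}
Elements with the same type over a model lie in the same coset of $A^{00}$. So Lemma \ref{L:average} shows that a definably amenable group is absorbing.

Conversely, let $A$ be absorbing and $\Phi$ admissible. A limit of types $s$ along the directed family in Proposition \ref{P:APhi}(2) gives a $\Phi$-type fixed by $A_\Phi$. The amenable group $A/A_\Phi$ acts on the compact space of all such $\Phi$-types, so it preserves a probability measure there. Letting $\Phi$ grow and passing to a limit, we get an invariant measure on all definable subsets of $A$.
\end{proof}

\subsection{Groups of dimension $0$ are absorbing}

\begin{proposition}\label{P:zero-absorbing}
Every $0$-dimensional definable group $A$ is absorbing.
\end{proposition}
\begin{proof}
We may assume that $A\sub T_n$. By compactness in $\widehat A$, the group is absorbing if and only if for each admissible $\Phi$, every $p\in\widehat A$ concentrates on a coset of some $\Stab_\Phi(s)$. By Fact \ref{F:sd}(3), each of these is a first-order condition on the parameters of $A$, so it can be checked in any one model $M$. Moreover, $\widehat A$ is the limit of a countable system of definable surjections, so any $M$-point of one of its terms comes from an $M$-definable type. Thus it suffices to absorb $p\in\widehat A$ when $A$ and $p$ are defined over a maximally complete model $M$ with $\Gamma(M)=\Rr$.

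Let $\phi(z,y)$ be a formula over $M$, with $y$ a tuple of field variables, whose instances form an admissible family. We shall find an $M$-definable type $q$ on $A$ such that
\begin{equation}\label{E:goal}
\text{the $\phi$-type of $aq$ is the same for all $a\models p|M$.}
\end{equation}
This is a closed condition on $M$-invariant types. So one such type will satisfy it for all $\phi$, and Lemma \ref{L:average} will finish the proof.

Apply Lemma \ref{L:lift}(1) to the formula $\phi(\pi(w)^{-1}\cdot z,y)$, and let $e$ bound the degrees in $(u,w)$ of the resulting polynomials. Let $V\sub K[u]$ and $W\sub M[u,w]$ be the spaces of polynomials of degree at most $e$. Put $D=\dim_MW$ and $\ell=D^2+1$. For $s\in\widehat A$ and $0\ne P\in V$, let $v_s(P)$ be the constant value of $z\mapsto v_z(P)$ on $s$. Then $v_s$ is a definable valuation on $V$.

\begin{claim}\label{C:diam}
There is a real $R\ge0$ such that every $p^{*N}$ concentrates on a single $\sim_R$-class.
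\end{claim}
\begin{proof}
By Corollary \ref{C:classes}(2) there is $R$ such that each translate $gph$ concentrates on one $\sim_R$-class. As $M$ is a model, we can take $R\in\Rr$. Let $a_1,a_1',\dots,a_N,a_N'$ be independent realisations of $p$. Replacing the factors of $a_1\cdots a_N$ by the $a_i'$, one at a time, never changes the $\sim_R$-class of the product.
\end{proof}

Let $\Delta$ be the convex subgroup of elements of $\Gamma$ that are infinitesimal with respect to $\Rr$.

\begin{claim}\label{C:volume}
There are $b\in A$, $s\in\widehat A$, a definable valuation $\nu$ on $V$, and $\eta\in\Delta$, such that
\[X^*=\{g\in A:\ |v_{bgs}(P)-\nu(P)|\le\eta\text{ for all }0\ne P\in V\}\]
belongs to $p^{*\ell}$.
\end{claim}
\begin{proof}
By compactness it suffices to do this for each positive real $\eta$ instead. Let $N=j\ell$, let $a_1,\dots,a_N$ be independent realisations of $p$ over $M$, and put
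\[s_i=a_1\cdots a_i\,p^{*(N-i)},\qquad \nu_i=v_{s_i}.\]
The set $\{z:v_z\ge\nu_{i-1}\text{ on }V\}$ belongs to $s_{i-1}$, because the inequality can be checked on an orthonormal basis for $\nu_{i-1}$. This set is defined over $Ma_{<i}$, over which $s_{i-1}$ and $s_i$ agree. Hence $\nu_{i-1}\le\nu_i$. By Claim \ref{C:diam}, (\ref{E:ultra}) and (\ref{E:gauss}), we also have $\nu_N\le\nu_0+enR$.

For definable valuations $\nu\le\nu'$ on $V$, let $[\nu':\nu]$ be the valuation of the determinant of a linear map taking a $\nu'$-orthonormal basis to a $\nu$-orthonormal one. This is additive in chains, and by elementary divisors
\[\max(\nu'-\nu)\le[\nu':\nu]\le\dim V\cdot\max(\nu'-\nu).\]
So $\nu_{i+\ell}-\nu_i\le enR\dim V/j$ for some $i$. Choose $j$ large, and take $b=a_1\cdots a_i$, $s=p^{*(N-i-\ell)}$ and $\nu=\nu_i$.
\end{proof}

The next claim says that what is left of the dependence on $g$ is linear algebra over $\bk$.

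\begin{claim}\label{C:flags}
There are a type $q_0$ on $A$, a set $X\in p^{*\ell}$, and families $F_1(g),\dots,F_D(g)$, $g\in X$, of subspaces of $\bk^D$, all definable over $M$, with the following property. For every $y$, the set $\{g\in X:\phi(z,y)\in gq_0\}$ is a Boolean combination of sets $\{g\in X:\alpha\in F_j(g)\}$, with $\alpha\in\bk^D$.
\end{claim}
\begin{proof}
Keep the notation of Claim \ref{C:volume}. Fix $\tilde b$ with $\pi(\tilde b)=b$, and let $x$ realise $s$ over $M\tilde b$ and the parameters of $s$. Let $q_0$ be the definable extension of $\tp(x/M)$, and let $X$ be the $M$-definable set with the same $M$-points as $X^*$. Then $X\in p^{*\ell}$, by finite satisfiability. It suffices to prove the property for $g$ and $y$ in $M$, with Boolean combinations of bounded length.

For $g\in X(M)$ and $P\in W$ put $\omega_g(P)=\tilde v_{bgx}(P(u,\tilde b))$. By the choice of $e$, for $y\in M$ the condition $\phi(gx,y)$ is a fixed Boolean combination of inequalities $\omega_g(P)\le\omega_g(Q)$, where $P,Q\in W$ depend only on $y$. The image $\omega(P)$ of $\omega_g(P)$ in $(\Gamma/\Delta)\cup\{\infty\}$ does not depend on $g$, since it equals $\nu(P(u,\tilde b))+\Delta$.

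Let $\lambda_1,\lambda_2,\dots$ represent the finite values of $\omega$ modulo $\Rr$, and put
\[E_i=\{P\in W:\omega(P)\ge\lambda_i\}\,/\,\{P\in W:\omega(P)>\lambda_i\}.\]
These are vector spaces over $\bk(M)$, of total dimension at most $D$. They are definable in $M$ by Fact \ref{F:sd}(5), because $\omega(P)\ge\omega(Q)$ means that $\nu(P(u,\tilde b))\ge\nu(Q(u,\tilde b))-\epsilon$ for all positive $\epsilon\in\Gamma(M)$. Embed their direct sum in $\bk^D$.

On polynomials with $\omega(P)=\lambda_i$, the value $\omega_g(P)$ depends only on the class of $P$ in $E_i$. So the conditions $\omega_g\ge\mu$ define a chain of subspaces of $E_i$. List the non-zero members of all these chains as $F_1(g),\dots,F_D(g)$, ordered by $i$ and by dimension, and padded with zero spaces. By Fact \ref{F:sd}(5) these families are definable in $M$.

Now consider one inequality $\omega_g(P)\le\omega_g(Q)$. Its truth does not depend on $g$ unless $\omega(P)=\omega(Q)\ne\infty$. In that case, after a common scaling, $P$ and $Q$ have non-zero classes $\alpha,\beta$ in some $E_i$. The inequality then says that every $F_j(g)$ containing $\alpha$ contains $\beta$.
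\end{proof}

Let $a_1,\dots,a_\ell$ be independent realisations of $p$ over $M$. For $0\le i\le\ell$, let $F_j^i$ be the subspace of those $\alpha\in\bk^D$ for which the formula $\alpha\in F_j(g)$ belongs to the type $a_1\cdots a_i\,p^{*(\ell-i)}$. It is definable over $Ma_{\le i}$. Choosing a basis of $F_j^{i-1}$ over which $a_i$ is generic, we see that $F_j^{i-1}\sub F_j^i$. As $\ell>D^2$, there is $i$ such that $F_j^{i-1}=F_j^i$ for all $j$.

Put $q=p^{*(\ell-i)}*q_0$. By Claim \ref{C:flags}, the spaces $F_j^i$ determine the $\phi$-type of $a_1\cdots a_i\,q$. So this $\phi$-type does not depend on the choice of $a_i\models p|Ma_{<i}$. Since $\phi$ is admissible, neither does the $\phi$-type of $a_iq$. Given two realisations of $p|M$, we may choose $a_{<i}$ generic over both. This proves (\ref{E:goal}).
\end{proof}

\section{The structure of groups of dimension $0$}\label{S:zero}

\textbf{Throughout this section $G$ is an $M$-definable group and $B\sub T_n$ is an $M$-definable normal subgroup of dimension $0$. The field $M$ may be trivially valued.}

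\subsection{A chain of normal subgroups}
We need two lemmas.

\begin{lemma}\label{L:noGamma}
Let a definable group $H$ be the union of a definable increasing chain of subgroups $(H_r)_{r\in\Gamma}$. Assume that $H_r=1$ for $r<0$, and that the coset space $H_{r'}/H_r$ is $(r'-r)$-short whenever $r<r'$. Then every $\Gamma$-internal section of $H$ is finite.
\end{lemma}
\begin{proof}
The hypothesis passes to sections, so assume that $H\sub\Gamma^m$ is infinite. By saturation some $H_r$ is infinite. Let $r_0$ be the infimum of such $r$. For every $\epsilon>0$ the group $H_{r_0-\epsilon}$ is finite, so $H_{r_0+\epsilon}$ is $\epsilon$-short. By the descending chain condition for o-minimal groups, $H_{r_0+\epsilon}$ is the same infinite group for all small $\epsilon$. One of its coordinate projections contains an interval, and we get a contradiction by taking $\epsilon$ infinitesimal with respect to the length of that interval.
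\end{proof}

\begin{lemma}\label{L:intersection}
Let $A$ be a $0$-dimensional definable group with no infinite $\Gamma$-internal quotient. Let $(N_y)$ be a definable family of subgroups such that each $A/N_y$ is $\delta$-short, and put $N=\bigcap_yN_y$. Then $A/N$ is $\delta$-short.
\end{lemma}
\begin{proof}
By Lemma \ref{L:short} and saturation, there is a definable family $\mathcal F$ of functions from $A$ into a fixed $\delta$-short set such that, for each $y$, the right cosets of $N_y$ are the fibres of some $f\in\mathcal F$. Close $\mathcal F$ under left and right translations. Then the sets $\{f=f'\}$, for $f,f'\in\mathcal F$, form an admissible family $\Psi$ of subsets of $A$.

Let $s\in\widehat A$, and let $Z$ be the set of $s$-germs of members of $\mathcal F$. By the majority rule the germ of $f$ is determined by the values of $f$ on a fixed finite Morley sequence, so $Z$ is $\delta$-short. The group $\Stab_\Psi(s)$ acts on $Z$, and its image in the permutation group of $Z$ is $\delta$-short, by Lemma \ref{L:closure}(3). If $g$ acts trivially then $N_ygx=N_yx$ for generic $x$ and each $y$, so $g\in N$. Hence the image of $\Stab_\Psi(s)$ in $A/N$ is $\delta$-short.

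By Propositions \ref{P:zero-absorbing} and \ref{P:APhi}, and Lemma \ref{L:closure}(2), the image of $A_\Psi$ in $A/N$ is $\delta$-short. Finally, $A/A_\Psi$ is $\Gamma$-internal, so it is finite.
\end{proof}

\begin{proposition}\label{P:chain}
There is an $M$-definable increasing chain $(B_r)_{r\in\Gamma}$ of subgroups of $B$, all normal in $G$, such that:
\begin{enumerate}
\item $B_r=1$ for $r<0$;
\item $B_{r'}/B_r$ is $(r'-r)$-short whenever $r<r'$;
\item $B/\bigcup_rB_r$ is $\Gamma$-internal.
\end{enumerate}
\end{proposition}
\begin{proof}
By Proposition \ref{P:zero-absorbing} the group $B$ is absorbing. Let $\Theta$ be as in Section \ref{ss:absorbing}, and let $\Phi$ be the admissible family of all sets
\[\{x\in B:\theta(x)\sim_r\theta'(x)\}\quad\text{and}\quad\{x\in B:\theta(x)\sim_rz\},\]
where $\theta,\theta'\in\Theta$, $r\in\Gamma$ and $z\in T_n$. For $s\in\widehat B$ put $S(s)=\Stab_\Phi(s)$ and
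\[S(s,\theta,r)=\{g\in S(s):\ s(x)\vdash\theta(gx)\sim_r\theta(x)\}.\]
By the choice of $\Phi$, for $g,g'\in S(s)$ we have
\begin{equation}\label{E:coset}
g'g^{-1}\in S(s,\theta,r)\iff s(x)\vdash\theta(g'x)\sim_r\theta(gx).
\end{equation}
The right-hand side is an equivalence relation, so $S(s,\theta,r)$ is a subgroup. Define
\[S(s,r)=\bigcap_{\theta\in\Theta}S(s,\theta,r),\qquad B_r=\bigcup_{s\in\widehat B}S(s,r).\]

As $\Theta$ contains the right translations, $S(s,r)\sub S(s*s',r)$. So the union is directed, by Proposition \ref{P:APhi}(1). Conjugation by $G$ permutes the groups $S(s,r)$, for fixed $r$. Thus $(B_r)$ is a chain of normal subgroups of $G$, and it is $M$-definable by Fact \ref{F:sd}(3). Clause (1) is clear.

For (3), fix $s$ and take $R$ as in Corollary \ref{C:classes}(2). If $g\in S(s)$ then $\theta_*(gs)$ and $\theta_*s$ concentrate on the same $\sim_R$-class, for every $\theta$. So $S(s)=S(s,R)$, and therefore $\bigcup_rB_r=B_\Phi$. Now apply Proposition \ref{P:APhi}(2).

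For (2), fix $s$, $\theta$ and $r<r'$, and let $x_1,\dots,x_j$ be a long Morley sequence of $s$. Given $g\in S(s,\theta,r')$, record for each $i$ the $\sim_r$-class of $\theta(gx_i)$ if $\theta(gx_i)\sim_{r'}\theta(x_i)$, and a blank otherwise. By Corollary \ref{C:classes}(1) the records form an $(r'-r)$-short set. By the majority rule most entries are not blank, so elements with the same record satisfy (\ref{E:coset}). Hence $S(s,\theta,r')/S(s,\theta,r)$ is $(r'-r)$-short.

By Lemma \ref{L:noGamma}, $S(s)$ has no infinite $\Gamma$-internal section. So Lemma \ref{L:intersection} applies to $S(s,r')$ and its intersections with the groups $S(s,\theta,r)$, $\theta\in\Theta$. It shows that $S(s,r')/S(s,r)$ is $(r'-r)$-short. Clause (2) follows by Lemma \ref{L:closure}(2).
\end{proof}

\subsection{The unbounded part}

\begin{proposition}\label{P:shape}
The group $B$ has a definable subgroup of short index which is a linear section.
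\end{proposition}
\begin{proof}
Here we may assume that $M$ is a model. Let $\Delta_0$ be the convex hull of $\Gamma(M)$. Choose $x\in B$ so that the $\Qq$-dimension of $(\Gamma(Mx)+\Delta_0)/\Delta_0$ is maximal. This is possible because $B$ is an image of a subset of $K^{n(n+1)}$. By saturation there is a proper convex subgroup $\Delta\supsetneq\Delta_0$ with $\Gamma(Mx)\cap\Delta\sub\Delta_0$. By Lemma \ref{L:trace}, $B_\Delta:=B\cap T_n(\Delta)$ is a subgroup of $B$, identified with $B(K_\Delta)$. Since $M\prec K_\Delta$, it suffices to prove the proposition in $K_\Delta$.

\begin{claim}\label{C:scales}
If $y\in B_\Delta x$ then $\Gamma(My)\cap\Delta\sub\Delta_0$.
\end{claim}
\begin{proof}
Choose a positive $\delta\in\Delta$ with $x\in(B\cap T_n(\delta))y$, and let $f:B\to\Gamma$ be $M$-definable. The set $f((B\cap T_n(\delta))y)$ is a finite union of points and intervals. Their lengths lie in $\Delta$, by shortness, and their endpoints lie in $\Gamma(My)+\Qq\delta$. Hence $f(x)\in\Gamma(My)+\Delta$. So the image of $\Gamma(My)$ in $\Gamma/\Delta$ contains that of $\Gamma(Mx)$, and already has the maximal dimension. The claim follows.
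\end{proof}

The sets $(B\cap T_n(\delta))y$ are $\delta$-short and uniformly definable in $\delta$ and $y$. So there is $k$ such that each coset $B_\Delta y$ meets at most $k$ of the $\Delta$-classes. Given $y\in B$, choose $w_1,\dots,w_k\in\GL_n(K)$ such that the classes $w_iT_n(\Delta)$ are distinct and cover $B_\Delta y$. Define
\[\psi:B(K_\Delta)\to\{1,\dots,k\}\times T_n(\Delta),\qquad \psi(g)=(i,w_i^{-1}(gy))\ \text{ if }gy\in w_iT_n(\Delta).\]
Here $gy$ is the product in $B$, while $w_i^{-1}$ acts linearly. The map $\psi$ is injective, and it is definable in $K_\Delta$ by Fact \ref{F:coarse}. The linear group $J=\GL_n(K_\Delta)\wr\mathrm{Sym}(k)$ acts on its target, and the orbit $J\psi$ does not depend on the choice of the $w_i$.

Let $\sh(y)$, the \emph{shape} of $B$ at $y$, be the code of this orbit. Then $\sh$ is a map from $B$ to some $K_\Delta^m\times T_l(\Delta)$, and it is $M$-definable in $\U_\Delta$. The group $B(K_\Delta)$ acts definably on shapes by $(a\psi)(g)=\psi(ga)$, and $a\cdot\sh(y)=\sh(ay)$.

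Let $y\in B_\Delta x$. By Claim \ref{C:scales} and Lemma \ref{L:lift}(2), $y$ lies in a model $N\supseteq M$ with $\Gamma(N)\cap\Delta\sub\Delta_0$. By Fact \ref{F:coarse}, $\sh(y)$ is definable over $N_\Delta$, whose value group is contained in $\Delta_0$. So the $T_l$-coordinate of $\sh(y)$ lies in $T_l(\Delta_0)$. Since $\Delta\ne\Delta_0$, the $T_l$-coordinate is bounded, in $K_\Delta$, on the orbit of $\sh(x)$. That orbit is $0$-dimensional, so it is short. Thus the stabiliser $B_1$ of $\sh(x)$ has short index.

Finally, let $\psi$ be a map as above for $y=x$. Let $H$ be the group of those $j\in J$ such that $j\circ\psi=a\psi$ for some $a\in B(K_\Delta)$. As $\psi$ is injective, $a$ is unique, and $j\mapsto a^{-1}$ is a definable homomorphism from $H$ onto $B_1$. So $B_1$ is a linear section.
\end{proof}

For the induction we need the subgroup to be normal and defined without new parameters.

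\begin{corollary}\label{C:coshort}
Assume that $B=\bigcup_rB_r$, with $(B_r)$ as in Proposition \ref{P:chain}. Then $B$ has an $M$-definable subgroup $N$ of short index which is normal in $G$ and is a linear section.
\end{corollary}
\begin{proof}
Let $(N_y)$ be an $M$-definable family of subgroups of short index, closed under conjugation by $G$, which contains the subgroup given by Proposition \ref{P:shape}. Put $N=\bigcap_yN_y$. We only have to show that $B/N$ is short.

Embed the sets $B/N_y$ uniformly in some $K^m\times T_l$. For $t>0$, let $N^t$ be the intersection of those $N_y$ for which $B/N_y\sub K^m\times T_l(t)$. By Lemmas \ref{L:noGamma} and \ref{L:intersection}, each $N^t$ has short index. Dividing by $N$, we may assume that $\bigcap_tN^t=1$.

Suppose that $B$ is not short. Then each $N^t$ is infinite, so by saturation $N^t\cap B_r$ is infinite for large $r$. On the other hand, for fixed $r$ the function $g\mapsto\inf\{t:g\notin N^t\}$ is bounded on the short set $B_r\setminus\{1\}$. So $N^t\cap B_r=1$ for large $t$. We can therefore choose increasing sequences $(t_i)$ and $(r_i)$ such that $A_i=N^{t_i}\cap B_{r_i}$ is infinite and $N^{t_{i+1}}\cap B_{r_i}=1$. Then multiplication $A_1\times\dots\times A_j\to B$ is injective for every $j$. This is impossible, as $B$ has finite dp-rank.
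\end{proof}

\section{Groups of positive dimension}\label{S:positive}

\textbf{Throughout this section $G\sub K^m\times T_n$ is an $M$-definable group of dimension $e>0$.} We give $G$ the topology induced by the valuation topology on $K^m$ and the discrete topology on $T_n$. A point of $G$ or of $K^e$ is \emph{generic over $A$} if it has dimension $e$ over $A$. Adding parameters from $0$-dimensional sorts, such as codes of balls, does not affect genericity.

\subsection{The adjoint action}
For a definable germ $f$ at $0\in K^e$, write $\ord f\ge N$ if $v(f(x))-Nv(x)$ is bounded below near $0$. A germ at $c$ is \emph{smooth} if for every $N$ there is a polynomial $P$ with $\ord(f(c+x)-P(x))\ge N$. If $q$ is a power of the characteristic exponent of $K$, we call $f$ \emph{$q$-smooth} if $f^q$ is smooth. For maps into $K^l$ these notions are taken coordinatewise. The composition of a $q$-smooth map and a $q'$-smooth map is $qq'$-smooth.

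\begin{lemma}\label{L:smooth}
Let $f$ be an $A$-definable partial function on $K^e$, defined at a point $c$ generic over $A$. Then $f$ is defined near $c$. If $f$ takes values in $T_n$ then it is constant near $c$. If it takes values in $K$ then it is $q$-smooth at $c$, where $q$ depends only on the formula defining $f$.
\end{lemma}
\begin{proof}
The boundary of a definable subset of $K^e$ has dimension less than $e$. So every $A$-definable set containing $c$ is a neighbourhood of $c$. This gives the first assertion. It also gives the second, since $c$ is then generic over $Af(c)$.

For the third, let $F=\acl(A)\cap K$. By quantifier elimination, the degree of $f(c)$ over $F(c)$ is bounded in terms of the formula. So for a bounded $q$ the element $f(c)^q$ is a simple root of a polynomial $P(c,y)$, with $P$ over $F$. By the implicit function theorem there is a ball $b$ around $f(c)^q$ such that, for $x$ near $c$, the polynomial $P(x,y)$ has a unique root in $b$, and this root is smooth in $x$. As $c$ is generic over $A$ and the code of $b$, the root equals $f(x)^q$ near $c$.
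\end{proof}

Let $a=(a',z)\in G$ be generic over $M$, and let $\kappa$ be a projection to $e$ field coordinates such that $\kappa(a)$ is generic over $M$. The fibre of $\kappa$ through $a$ has finite image in $K^m$. Choose a ball $b$ around $a'$ containing no other point of that image. Over each point near $\kappa(a)$ there is then exactly one point of $G\cap(b\times\{z\})$, and it varies continuously, by Lemma \ref{L:smooth}. So $\kappa$ is a homeomorphism near $a$. We call it a \emph{chart} at $a$.

\begin{lemma}\label{L:translate}
There is $q$ with the following property. If $a,b\in G$ are generic over $M$ and $b=hah'$, then $x\mapsto hxh'$ maps a neighbourhood of $a$ homeomorphically onto a neighbourhood of $b$, and is $q$-smooth in charts.
\end{lemma}
\begin{proof}
If $a$ is generic over $M\cup\{h,h'\}$, this follows from Lemma \ref{L:smooth}. In general, choose $c\in G$ generic over all the data, and write the map as the composition of
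\[x\mapsto cx,\qquad x\mapsto xh',\qquad x\mapsto(hc^{-1})x.\]
The point $a$ is generic over $c$, the point $ca$ is generic over $h'$, and $b$ is generic over $hc^{-1}$. So the first case applies to each of the three maps.
\end{proof}

Let $C$ be the set of elements of $G$ whose conjugacy class has dimension $0$. It is an $M$-definable normal subgroup.

\begin{proposition}\label{P:adjoint}
The group $G/C$ embeds definably into some $\GL_l(K)$, and $C$ is absorbing.
\end{proposition}
\begin{proof}
Fix $a\in G$ generic over $M$, and a chart at $a$ translated so that $\kappa(a)=0$. The maps $x\mapsto gxa^{-1}g^{-1}a$ form an action of $G$ fixing $a$. By Lemma \ref{L:translate}, in the chart they give an action by $q$-smooth germs $\tau_g$ at $0\in K^e$.

The germ $\tau_g$ is trivial exactly when $C_G(g)a$ is a neighbourhood of $a$. This implies $\dim C_G(g)=e$, that is, $g\in C$. Conversely, if $g\in C$ then $C_G(g)$ is a neighbourhood of each of its generic points $b$, and we apply Lemma \ref{L:translate} to $x\mapsto xb^{-1}a$. So $C$ is the kernel of the action.

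The function $\gamma\mapsto\inf\{v(\tau_g(x)-x):v(x)\ge\gamma\}$ is eventually infinite, or eventually affine with slope in a finite set independent of $g$. So there is $N$ such that $\ord(\tau_g(x)-x)\ge N$ implies $g\in C$. Let $\mathcal V$ be the $K$-span of the coordinates of all the germs $\tau_g$, and put
\[\mathcal V_N=\{f\in\mathcal V:\ \ord(f\circ\tau_g)\ge N\text{ for all }g\in G\}.\]
Both spaces are $G$-invariant. Since $\ord\tau_g\ge1/q$, the space $\mathcal V_N$ contains every $f\in\mathcal V$ with $\ord f\ge qN$. All members of $\mathcal V$ are $q$-smooth, so $\mathcal V/\mathcal V_N$ has finite dimension. Membership in $\mathcal V_N$ is a first-order condition, so the action of $G$ on this quotient is definable. If $g$ acts trivially on it then $\ord(\tau_g(x)-x)\ge N$. Hence the kernel is $C$.

Now let $p\in\widehat C$. Each $g\in C$ centralises $U_\gamma a^{-1}$ for large $\gamma$, where $U_\gamma$ is the neighbourhood of $a$ of valuative radius $\gamma$. Definable functions into $\Gamma$ are constant on $p$, so $p$ concentrates on $D=C_G(U_\gamma a^{-1})\sub C$ for a single $\gamma$. As $\dim C_G(D)=e$, the group $D/Z(D)$ has dimension $0$. By Proposition \ref{P:zero-absorbing} and Corollary \ref{C:amenable} it is definably amenable, and hence so is $D$. By Corollary \ref{C:amenable} again, some member of $\widehat D$ absorbs $p$.
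\end{proof}

\subsection{Reduction to dimension $0$}
We use the following special case of a theorem of Wang, which extends \cite[Proposition 6.1]{HR}.

\begin{fact}[{\cite[\S3]{Wang}}]\label{F:wang}
If $A$ is a definably amenable group definable in $\mathrm{ACVF}$ then there is a relatively definable homomorphism from $A^{00}$ into an algebraic group over $K$ whose kernel has dimension $0$.
\end{fact}

\begin{proposition}\label{P:reduction}
There is an $M$-definable normal subgroup $B\le G$ of dimension $0$ such that $G/B$ has a tower.
\end{proposition}
\begin{proof}
By Proposition \ref{P:adjoint}, Fact \ref{F:wang} applies to $C$. By Proposition \ref{P:APhi}(3) and compactness, there are an $M$-definable admissible $\Phi$ and a definable homomorphism from $C_\Phi$ into an algebraic group with $0$-dimensional kernel $N$. The group $G/C$ is linear and $C/C_\Phi$ is $\Gamma$-internal.

A $0$-dimensional subgroup of $C_\Phi$ has finite image in an algebraic group. So the conjugates of $N$ under $G$ and under automorphisms of $\U$ over $M$ are commensurable, uniformly by saturation. Their intersection $B$ is therefore a finite subintersection. Thus $B$ is $M$-definable and normal in $G$, and $C_\Phi/B$ embeds definably into an algebraic group.

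It remains to find a $G$-tower of $C_\Phi/B$. By Baldwin--Saxl, a $G$-invariant subgroup $H$ of finite index embeds in a connected algebraic group. By Chevalley's theorem, the latter is an extension of an abelian variety $\mathbf A$ by a linear group $\mathbf L$. Put $H_1=H\cap\mathbf L(K)$.

Any definable homomorphism $H_1\to\mathbf A(K)$ has finite image. Indeed, the Zariski closure of its graph is an algebraic group of dimension $\dim H_1$, so it is finite over the closure of $H_1$, and hence affine. It follows that the $G$-conjugates of $H_1$ are uniformly commensurable, so their intersection $H_2$ is a finite subintersection. Then $H_2$ is linear and $G$-invariant, and $H/H_2$ embeds in a power of $\mathbf A(K)$.
\end{proof}

\section{Lifting sections from a residue field}\label{S:lifting}

We show that a short section of an algebraic group over $K_\Delta$ is also one over $K$. Some care is needed, because the two fields may have different characteristics.

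\subsection{Linear sections}

\begin{fact}\label{F:prasad}
Let $\mathbf S$ be a semisimple algebraic group of adjoint type, and let $N\trianglelefteq H$ be open definable subgroups of $\mathbf S(K)$. Let $\mathbf S'$ be the product of the simple factors to which $H$ has unbounded projection. Then $\mathbf S'(K)\sub N$.
\end{fact}
\begin{proof}
By a theorem of Tits, see \cite{Pra}, proper open subgroups of a simple factor $\mathbf S_i(K)$ are bounded when the valuation has rank $1$. For definable subgroups this transfers to all models. If the projection of $H$ is the whole simple group $\mathbf S_i(K)$, then $N\cap\mathbf S_i(K)$ is a non-trivial normal subgroup of it.
\end{proof}

\begin{lemma}\label{L:truncated}
A short linear section is a section of $\GL_n(\CO/t\CO)$, for some $n$ and some non-zero $t\in\m$.
\end{lemma}
\begin{proof}
Write the group as $X=H/N$ with $H\le\GL_n(K)$ and $\dim H$ minimal. Let $\mathbf H$ be the identity component of the Zariski closure of $H$, and put $H^\circ=H\cap\mathbf H(K)$ and $N^\circ=N\cap H^\circ$. As $\dim X=0$, both are open in $\mathbf H(K)$.

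Apply Fact \ref{F:prasad} to their images in the adjoint semisimple quotient $\mathbf S$ of $\mathbf H$. The group $H$ acts on the Borel subgroups of $\mathbf S'$, and $N$ is transitive on them. So the stabiliser in $H$ of a Borel subgroup maps onto $X$. By minimality $\mathbf S'=1$, that is, $H^\circ$ has bounded image in $\mathbf S(K)$.

The valuations of the characters of $\mathbf H$ give a homomorphism $\chi:H^\circ\to\Gamma^j$, whose kernel is normal in $H$. Definable subgroups of $\Gamma^j$ are cut out by rational linear equations, so they have no non-trivial short quotients. Hence $\chi(N^\circ)=\chi(H^\circ)$. The group $H/\ker\chi$ is an extension of a finite group by a $\Qq$-vector space, so it splits. Replace $H$ by the preimage of a finite complement, which still maps onto $X$.

The reductive quotient of $\mathbf H$ is finite over the product of $\mathbf S$ and its maximal quotient torus. So $\ker\chi$ has bounded image in it. Consequently, in a suitable basis $H$ is block triangular, with diagonal blocks invertible over $\CO$. Conjugating by block scalar matrices, we write $H$ as the union of a definable increasing chain of bounded subgroups. Since $X$ is short, one of them maps onto $X$. We may thus assume that $H\le\GL_n(\CO)$. Finally, $N$ is open in $H$, so it contains the kernel of $H\to\GL_n(\CO/t\CO)$ for some $t$.
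\end{proof}

\subsection{Abelian varieties}

\begin{fact}\label{F:AV}
Let $\Delta$ be a proper convex subgroup of $\Gamma$, possibly $0$, and let $\mathbf A$ be an abelian variety over $K_\Delta$. Then there are an embedding $\mathbf A\sub\mathbb P^l$ and an abelian variety $\mathbf A'\sub\mathbb P^l$ over $K$ such that the reduction map $\mathbb P^l(K)\to\mathbb P^l(K_\Delta)$ restricts to a surjective homomorphism $\mathbf A'(K)\to\mathbf A(K_\Delta)$.
\end{fact}
\begin{proof}
If the two fields have the same characteristic, lift $K_\Delta$ to a subfield of $\CO_\Delta$. Otherwise, use the theorem of Mumford and Norman--Oort, \cite{NO}, that a polarised abelian variety over an algebraically closed field of characteristic $p$ lifts to characteristic $0$. With Hensel's lemma, it gives the statement in some algebraically closed valued field of characteristic $0$ whose residue field extends $K_\Delta$. Once the degrees of the equations are fixed, the statement is a first-order condition on the coefficients defining $\mathbf A$. The type of a tuple from the residue field is determined by its field type, so the statement holds in $(K,\CO_\Delta)$ as well.
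\end{proof}

\begin{proposition}\label{P:lifting}
Let $0<\delta\in\Delta$, and let $X\sub T_n(\delta)$ be a definable group. Assume that $X$, viewed as a group definable in $K_\Delta$, is of one of the three kinds in Theorem \ref{T:main}. Then it is of the same kind in $K$.
\end{proposition}
\begin{proof}
The group $X$ is short in $K_\Delta$. In each case we use Lemma \ref{L:closure}(4) to see that the maps involved are definable in $\U$.

If $X$ embeds in $\Delta^j$ then the image is bounded, so the embedding is definable in $\U$. If $X$ is a linear section then, by Lemma \ref{L:truncated}, it is a section of $\GL_n(\CO/t\CO)$ with $v(t)\in\Delta$. This ring is the same for $K$ and for $K_\Delta$, so $X$ is a section of $\GL_n(\CO)$ in $\U$.

Now let $X=H/N$ with $H\le\mathbf A(K_\Delta)$. Then $N$ is open in $H$. Small balls around the origin, in local coordinates, are open definable subgroups of $\mathbf A(K_\Delta)$. Choose such a subgroup $U$ with $U\cap H\sub N$. Replacing $H$ and $N$ by $H+U$ and $N+U$, we may assume that $N$ is open in $\mathbf A(K_\Delta)$.

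Take $\mathbf A'$ as in Fact \ref{F:AV}. Subtraction on $\mathbf A$ is a morphism of projective varieties, so it is uniformly continuous. Hence there is $t\in\m$, with $v(t)\in\Delta$, such that points of $\mathbf A(K_\Delta)$ with the same image in $\mathbb P^l(\CO/t\CO)$ differ by an element of $N$. Let $H'$ be the preimage of $H$ in $\mathbf A'(K)$. Then $H'$ is the preimage of a subset of the $v(t)$-short set $\mathbb P^l(\CO/t\CO)$, and the surjection $H'\to X$ factors through that subset. So both are definable in $\U$.
\end{proof}

\section{The main theorems}\label{S:main}

\subsection{Existence of towers}
We restate Theorem \ref{T:main}.

\begin{theorem}
Every definable group $G$ has a tower.
\end{theorem}
\begin{proof}
The group $G$ is defined over some $M$ of finite rank $m$. We argue by induction on $m$, for all models of $\mathrm{ACVF}$ at once.

By Proposition \ref{P:reduction} it suffices to find a $G$-tower of an $M$-definable normal subgroup $B$ of dimension $0$. By Proposition \ref{P:chain} we may assume that $B=\bigcup_rB_r$. Dividing by the subgroup in Corollary \ref{C:coshort}, and replacing the $B_r$ by their images, we may also assume that $B$ is short. Embed $B$ in $T_n$ over $M$.

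Suppose that $m=0$. The supremum of $d(z,\CO^n)$ on $B$ lies in $\Gamma(M)=0$. So $B\sub\bk^n$, and $B$ is definably isomorphic to an algebraic group over $\bk$. Its identity component and its largest connected linear subgroup are invariant under definable automorphisms. The resulting factors are a finite group, an abelian variety over $\bk$, and a subgroup of some $\GL_l(\bk)$. The second is a section of an abelian variety over $K$, by Fact \ref{F:AV}, and the other two are linear sections.

Now let $m>0$, and let $\Delta_M$ be the largest proper convex subgroup of $\Gamma(M)$. Enlarging $M$ without changing its rank, we may assume that it is maximally complete and that $\Gamma(M)/\Delta_M\cong\Rr$. Let $\Delta$ be the largest convex subgroup of $\Gamma$ with $\Delta\cap\Gamma(M)=\Delta_M$. By saturation $\Delta$ has elements above $\Delta_M$. The field $M_\Delta$ has rank $m-1$.

Fix $r\in\Gamma(M)$, and consider the $\U_\Delta$-definable group
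\[\bar B=\bigcup_{\delta\in\Delta}B_{r+\delta}\ \Big/\ \bigcap_{\delta\in\Delta}B_{r-\delta}.\]
Let $E$ be the group of automorphisms of $\bar B$ induced by conjugation in $G$.

\begin{claim}\label{C:descent}
The group $\bar B\rtimes E$ is isomorphic, definably in $\U_\Delta$, to a group definable over $M_\Delta$ in $K_\Delta$.
\end{claim}
\begin{proof}
The set of all pairs $(\delta',gB_{r-\delta'})$, with $\delta'>0$ and $g\in B$, has dimension $0$. Embed it in some $T_l$ over $M$. For $\delta>0$ let $Z_\delta$ consist of the pairs with $\delta'\le\delta$ and $g\in B_{r+\delta}$. By Proposition \ref{P:chain}(2) and Lemma \ref{L:closure}(1), $Z_\delta$ is $\delta$-short. So there are $k,C\in\Nn$ such that every $Z_\delta$ is covered by $k$ balls of radius $C\delta$. In particular, $Z_\Delta=\bigcup_{0<\delta\in\Delta}Z_\delta$ meets at most $k$ of the $\Delta$-classes.

We check that each of these classes contains a lattice from $M$. Let $(\Lambda,\xi)\in Z_\Delta$. For every $\epsilon\in\Gamma(M)$ above $\Delta$, the set $Z_\epsilon$ is defined over the model $M$, so there is $\Lambda_\epsilon\in S_l(M)$ with $d(\Lambda,\Lambda_\epsilon)\le C\epsilon$. Restrict to $M^l$ the valuation whose unit ball is $\Lambda$, and reduce its values modulo $\Delta$. We obtain a real-valued valuation on $M^l$. The coarsened valuation on $M$ is maximally complete with value group $\Rr$, so there is an orthonormal basis. Let $\Lambda_0\in S_l(M)$ be the lattice it spans. Then $d(\Lambda_0,\Lambda_\epsilon)\le(C+1)\epsilon$ for all $\epsilon$ as above, and hence $d(\Lambda_0,\Lambda)\in\Delta$.

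Thus there is an injection $Z_\Delta\to\{1,\dots,k\}\times T_l(\Delta)$ which is $M$-definable in $\U_\Delta$. The class of $g$ in $\bar B$ is interdefinable with the subset $\{(\delta',gB_{r-\delta'}):0<\delta'\in\Delta\}$ of $Z_\Delta$. By Fact \ref{F:coarse}, taking codes of these subsets identifies $\bar B$, over $M$, with an $M_\Delta$-definable group in $K_\Delta$. Taking codes of graphs does the same for $E$ and its action.
\end{proof}

\begin{claim}\label{C:step}
There is $\epsilon\in\Gamma(M)$, above $\Delta_M$, such that $B_{r+\epsilon}/B_{r-\epsilon}$ has a $G$-tower.
\end{claim}
\begin{proof}
By Claim \ref{C:descent} and induction, $\bar B\rtimes E$ has a tower in $K_\Delta$. Fix $\delta\in\Delta$ above $\Delta_M$. The group $X=B_{r+\delta}/B_{r-\delta}$ is an $E$-invariant section of $\bar B$, so it inherits a series of $G$-invariant subgroups whose factors are of the three kinds in $K_\Delta$.

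The group $X$ is $\delta$-short. By Lemma \ref{L:closure}(4) the subgroups in the series are definable in $\U$, and by Lemma \ref{L:short} each factor embeds into a ball in some $T_l(\Delta)$. By Fact \ref{F:coarse}, this copy of the factor is definably isomorphic, in $K_\Delta$, to the one coming from $\bar B$. So Proposition \ref{P:lifting} shows that the series is a $G$-tower of $X$.

The set of $\epsilon>0$ for which $B_{r+\epsilon}/B_{r-\epsilon}$ has a $G$-tower given by the same formulas is $M$-definable and contains $\delta$. By o-minimality it contains an element of $\Gamma(M)$ larger than $\delta$.
\end{proof}

Since $B$ is short, $B=B_R$ for some positive $R\in\Gamma(M)$, and $B_{-R}=1$. The image of $[-R,R]$ in $\Gamma(M)/\Delta_M\cong\Rr$ is compact. So finitely many of the intervals $(r-\epsilon,r+\epsilon)$ given by Claim \ref{C:step} cover $[-R,R]$. We get $-R=r_0<\dots<r_j=R$ such that each $B_{r_{i+1}}/B_{r_i}$ is a $G$-invariant section of a group with a $G$-tower. Hence $B$ has a $G$-tower.
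\end{proof}

\subsection{The Tits alternative}

\begin{proof}[Proof of Theorem \ref{T:tits}]
Let $\mathcal T$ be the class of groups in which every subgroup is elementary amenable or contains a non-abelian free group. It is closed under extensions and directed unions. It contains the finite and the solvable groups, and all linear groups, by \cite{Tits}. A group interpretable in a trivially valued field embeds in its points over a non-trivially valued extension. So it suffices to show that $G(M)\in\mathcal T$ whenever $G$ is defined over a model $M$ of finite rank. We use induction on the rank, and work with $M$-points.

By Theorem \ref{T:main} we may assume that $G=H/N$ is a linear section. Let $\mathbf N$ be the Zariski closure of $N$. The group $H/(H\cap\mathbf N)$ is linear, so we may assume that $H\sub\mathbf N$. Passing to a subgroup of finite index and dividing by a solvable normal subgroup, we may assume that $\mathbf N$ is semisimple of adjoint type. By Fact \ref{F:prasad} we can divide by the factors on which $H$ is unbounded. So we may assume that $H\le\GL_n(\CO)$ and that $N$ is open in $H$.

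Let $\Delta$ be the largest proper convex subgroup of $\Gamma(M)$. By Fact \ref{F:coarse}, the images $\bar H,\bar N$ in $\GL_n(M_\Delta)$ are definable in $M_\Delta$. If $\Delta=0$ they are algebraic groups, and $\bar H/\bar N$ is linear. Otherwise $\bar H/\bar N\in\mathcal T$ by induction.

Any finitely many elements of the kernel of $H/N\to\bar H/\bar N$ are represented by matrices congruent to $1$ modulo a single $c\in\m_\Delta$. Their commutators of length $j$ are congruent to $1$ modulo $c^j$. Since $c^j\to0$ in $M$, these commutators lie in $N$ for large $j$. So the kernel is locally nilpotent, and $G(M)\in\mathcal T$.

The last assertion of the theorem holds because periodic elementary amenable groups are locally finite, \cite{Chou}.
\end{proof}

\section{Examples}\label{S:examples}

\begin{example}
Let $0\ne a\in\m$, and let $B$ be the kernel of $\SL_3(\CO/a\CO)\to\SL_3(\bk)$. It has dimension $0$. Since $\m^2=\m$, its elementary matrices generate a non-trivial perfect subgroup, so $B$ is not solvable. For $0\le r<v(a)$ let $B_r$ be the congruence subgroup of level $v(a)-r$, and put $B_r=B$ for $r\ge v(a)$. This chain has the properties listed in Proposition \ref{P:chain}.

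Let $\Delta$ be the convex subgroup of elements infinitesimal with respect to $v(a)$. The group $\bar B$ of Section \ref{S:main} is $(K_\Delta/\CO)^8$ at $r=0$ and $K_\Delta^8$ at $r=v(a)/2$. At $r=v(a)$ it is the principal congruence subgroup of $\SL_3(K_\Delta)$. So the non-solvable part of $B$ is detected by the adjoint action over $K_\Delta$, at the top of the chain.
\end{example}

We end with the groups that do not come from algebraic groups. For a lattice $Y\sub\Rr^e$, the torus $\Rr^e/Y$ is interpretable in $(\Rr,+,<)$, as a quotient of a box. Its connected definable subgroups are the images of those subspaces that are spanned both by vectors from $\Zz^e$ and by vectors from $Y$. Definable homomorphisms between such tori are induced by rational linear maps.

Call $\Rr^e/Y$ \emph{polarisable} if there is a positive definite symmetric bilinear form $b$ on $\Rr^e$ with $b(Y,\Zz^e)\sub\Qq$. This property passes to connected definable subgroups and, by taking orthogonal complements, to definable quotients.

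\begin{fact}[Raynaud uniformisation, \cite{BL}]\label{F:raynaud}
Let $M$ be a complete model with $\Gamma(M)=\Rr$, and let $\mathbf A$ be an abelian variety over $M$. There is a surjective homomorphism $\trop$ from $\mathbf A(M)$ onto a polarisable torus, whose kernel is the group of $\CO(M)$-points of a smooth formal group scheme with semiabelian special fibre. On each member of a finite affinoid cover of $\mathbf A$, the map $\trop$ is given by valuations of invertible analytic functions.
\end{fact}

The map $\trop$ is definable in $M$. Indeed, the cover can be refined to one by rational domains in the standard affinoid charts of a projective embedding. Both these domains and the valuations of invertible functions on them are unchanged when the analytic functions involved are replaced by close algebraic approximations.

\begin{proof}[Proof of Theorem \ref{T:torus}]
Let $T=\Rr^2/Y$, and let $P$ be the matrix of the given basis of $Y$. The torus $T$ is not polarisable. Otherwise $SP=Q$ for some symmetric $S$ and some invertible rational $Q$, and the symmetry of $PQ^{-1}=S^{-1}$ is a non-trivial rational relation between the entries of $P$.

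No non-zero vector of $Y$ spans a rational line, so the proper definable subgroups of $T$ are finite. Hence every infinite section of $T$ maps definably onto $T$. Suppose, towards a contradiction, that there is a definable surjection $\lambda:H\to T$, where $H$ is a definable subgroup of an algebraic group. As $T$ is divisible, we may take that algebraic group to be connected. The kernel of $\lambda$ has the same dimension as $H$, so it is open in $H$.

Assume first that the residue characteristic is $p>0$. Our assumption depends only on the type of $P$, so we may work in a complete model $M$ with value group $\Rr$ and residue field $\overline{\mathbb F}_p$. Call $h$ \emph{topologically torsion} if $h^{j!}\to1$. Units of $\CO(M)$, unipotent matrices and elements of the kernel of $\trop$ are all topologically torsion. If $h\in H$ is topologically torsion then $\lambda(h)$ is torsion, because $\ker\lambda$ is open. Note also that a definable torsion subgroup of $T$ is finite.

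Let $\mathbf L$ be the linear part of the ambient algebraic group, and let $h\in H\cap\mathbf L(M)$. Some power of $h$ lies in a connected commutative algebraic subgroup $\mathbf C\le\mathbf L$, which is the product of a torus and a unipotent group. The valuation gives a homomorphism $\mathbf C(M)\to\Rr^j$ whose kernel consists of topologically torsion elements. So, up to a finite group, $\lambda(H\cap\mathbf C(M))$ is a definable quotient of a subspace of $\Rr^j$. Such a quotient is torsion-free, so $\lambda(H\cap\mathbf C(M))\ne T$. Thus $\lambda(h)$ is torsion, and $\lambda(H\cap\mathbf L(M))$ is finite.

Multiplying $\lambda$ by an integer, we may therefore assume that $H\le\mathbf A(M)$ for an abelian variety $\mathbf A$. In the same way, we may assume that $\lambda$ vanishes on $H\cap\ker(\trop)$. Then $T$ is a section of the polarisable torus in Fact \ref{F:raynaud}, which is a contradiction.

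Finally, assume that the residue characteristic is $0$. Since the entries of $P$ are linearly independent over $\Qq$, the formulas defining $H$ and $\lambda$ work, with suitable parameters, for all $P'$ in a non-empty open subset of $\Gamma^4$. This is expressed by a sentence, so it also holds in characteristic $p$ for large $p$. Every non-empty open subset of $\Rr^4$ contains a point with linearly independent coordinates, and this contradicts the first case.
\end{proof}

Our proof bounds the length of a tower only within each definable family.

\begin{question}
Is the length of a shortest tower of $G$ bounded in terms of the dp-rank of $G$? Does Theorem \ref{T:main} have an analogue in real closed valued fields?
\end{question}

\end{document}
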